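\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\1}{\mathsf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Localization for speckle potentials]{Anderson localization for speckle potentials and for Gaussian potentials with long-range correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

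\begin{abstract}
We study the operators $-\Delta+\lambda F(\varphi)$ on $\R^d$, where $\varphi$ is a stationary Gaussian field and $F$ is a homogeneous polynomial. We assume that $\varphi$ is H\"older continuous and that its correlations decay as some power of the distance, however small. We prove that the low-lying spectrum is pure point, that the eigenfunctions decay exponentially and that wave packets do not spread. This covers, in every dimension, the laser speckle potentials of either sign used in cold-atom experiments. It also covers Gaussian potentials with oscillating, non-integrable covariance, such as monochromatic random waves. Independence at a distance is replaced by a change of measure that dilates the field in many distant cubes at once.
\end{abstract}

\maketitle

\section{Introduction and Results}

Near the edge of the spectrum, Anderson localization has been proved for most random potentials that are assembled from independent short-range ingredients. The disorder used to observe it with cold atoms \cite{Billy,Kondov,Jend} is of another kind. It is a laser speckle pattern, that is, plus or minus the squared modulus of a complex Gaussian field whose Fourier transform is confined by an aperture. Such a field is real analytic, so its values in any ball determine it everywhere. Its correlations oscillate and are typically not integrable. To our knowledge, localization has remained unproved in $d\ge2$ for these potentials, and also for Gaussian potentials with such correlations. We settle both cases at the edge of the spectrum.

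Let $d,m\ge1$ and let $\varphi\colon\R^d\to\R^m$ be a centered stationary Gaussian field with covariance $\mathsf C(x):=\E[\varphi(x)\varphi(0)^{\mathsf T}]$. Let $F$ be a non-zero homogeneous polynomial on $\R^m$ of degree $p\ge1$. Our object is the operator
\begin{equation}
H:=-\Delta+V,\qquad V(x):=\lambda F(\varphi(x)),\qquad\lambda>0,
\end{equation}
on $L^2(\R^d)$. Throughout, $|\cdot|$ is the maximum norm of a vector and $\Lambda_L(x):=x+(-L,L)^d$. We write $\|u\|_\Lambda$ for the norm in $L^2(\Lambda)$.

\begin{assumption}\label{ass}
$\mathsf C(0)$ is the identity matrix, and there are $C_0<\infty$, $\theta\in(0,1]$ and $\eta>0$ such that, for all $x\ne0$,
\begin{equation}\label{E:ass}
\E|\varphi(x)-\varphi(0)|^2\le C_0|x|^{2\theta}\quad\text{and}\quad\|\mathsf C(x)\|\le C_0|x|^{-\eta}.
\end{equation}
\end{assumption}

The condition on $\mathsf C(0)$ is a normalization, since a linear map can be absorbed into $F$. The first bound gives a continuous version of $\varphi$ that is almost surely $O(\sqrt{\log|x|})$ at infinity. Hence $H$ is essentially self-adjoint on $C_c^\infty(\R^d)$ \cite[Theorem~X.38]{RS}.

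We say that $H$ is \emph{localized} in $J\subset\R$ if, for some non-random $\mu>0$, the following holds almost surely. The spectrum of $H$ in $J$ is pure point, and each eigenfunction $u$ with eigenvalue in $J$ obeys $\|u\|_{\Lambda_1(y)}\le C_ue^{-\mu|y|}$ for all $y\in\Z^d$.

\begin{theorem}[Localization at the spectral edge]\label{T:main}
Suppose Assumption~\ref{ass}. For each $\lambda>0$ there is $E_0=E_0(\lambda)\in(0,\infty)$ such that:
\begin{enumerate}
\item[$(-)$] If $F$ takes a negative value, then $\sigma(H)=\R$ almost surely and $H$ is localized in $J:=(-\infty,-E_0]$. Moreover, $E_0(\lambda)\to0$ as $\lambda\downarrow0$.
\item[$(+)$] If $F\ge0$, then $\sigma(H)=[0,\infty)$ almost surely and $H$ is localized in $J:=[0,E_0]$. Moreover, $E_0(\lambda)\to\infty$ as $\lambda\to\infty$.
\end{enumerate}
\end{theorem}

Taking $m=1$ and $F(z)=z$ gives low-energy localization for every stationary Gaussian potential obeying \eqref{E:ass}. One example, for $d\ge2$, is the monochromatic random wave, whose spectral measure is uniform on the unit sphere. Taking $m=2$ and $F(z)=\pm\frac12(z_1^2+z_2^2)$ gives:

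\begin{corollary}[Speckle potentials]\label{C:speckle}
Let $\nu$ be a compactly supported probability measure on $\R^d$ whose Fourier transform is $O(|x|^{-\eta})$ for some $\eta>0$. Let $\mathcal A$ be the circular complex Gaussian field with spectral measure $\nu$. For each $\lambda>0$, the operator $-\Delta+\lambda|\mathcal A|^2$ is localized in an interval $[0,E_0]$, and $-\Delta-\lambda|\mathcal A|^2$ is localized in a half-line $(-\infty,-E_0]$. The first operator is localized in any prescribed bounded interval once $\lambda$ is large.
\end{corollary}

The two signs correspond to blue-detuned and red-detuned light. The standard choices of $\nu$ are uniform on an interval, on a disc, or on a sphere in $\R^3$. Their covariances decay as $|x|^{-1}$, $|x|^{-3/2}$ and $|x|^{-1}$, so all three are included.

The experiments measure absence of transport. This also follows:

\begin{theorem}[Dynamical localization]\label{T:dyn}
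In the setting of Theorem~\ref{T:main} there is $\zeta>0$ such that, almost surely, for each compact interval $I\subset J$, each $x\in\Z^d$ and all but finitely many $y\in\Z^d$,
\begin{equation}
\sup_{t\in\R}\,\bigl\|\1_{\Lambda_1(y)}\,e^{-itH}\,\1_I(H)\,\1_{\Lambda_1(x)}\bigr\|\le e^{-|x-y|^\zeta}.
\end{equation}
In particular, if $f$ has compact support, then all spatial moments of $e^{-itH}\1_I(H)f$ are bounded uniformly in time.
\end{theorem}

Some decay of $\mathsf C$ is necessary, as a Gaussian field can be periodic, and then $H$ has no eigenvalues. We do not know whether $\mathsf C(x)\to0$ alone suffices. We make no claim about energies outside $J$.

\section{Road map to proofs}\label{S:road}

Our starting point is the work of Biskup and K\"onig \cite{BK} on the top eigenvalues of the lattice Anderson model with i.i.d.\ potential. We borrow two of their ideas. The first is to control the law of a local eigenvalue by moving, rigidly, only that part of the field on which the eigenvalue depends, at the price of an explicit Radon--Nikodym derivative. The second is to deduce the decay of an eigenfunction deterministically from a spectral gap. In \cite{BK} the first idea is applied to one region, and different regions are independent. We apply it to arbitrarily many regions simultaneously, and this takes the place of independence.

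We fix some conventions. A \emph{cube of size $L$} is a set $\Lambda_L(x)$ with $x\in\Z^d$ and an integer $L\ge L_0$. The Dirichlet restriction of $H$ to a cube $\Lambda$ is $H_\Lambda$. The exponents we use are
\begin{equation}\label{E:exp}
\begin{aligned}
a&:=p+3,& c_1&:=2a+d(1+a/\theta)+1,\\
c_2&:=2c_1+a+1,\qquad& c_3&:=c_1+d(p+3)+2.
\end{aligned}
\end{equation}
In case $(+)$ we need a small length $R$, the reciprocal of an integer. We set $E_*:=(C_dR^2)^{-1}$, with $C_d$ from \eqref{E:poinc} below, and take $R$ so small that $E_*\ge4$.

The integer $L_0$ is assumed large. How large depends on $F$, $R$ and the law of $\varphi$, but not on $\lambda$, and the same goes for the constants $C,c>0$. The coupling is restricted by $\lambda\le L_0$ and, in case $(+)$, by $\lambda\ge L_0^{-1/4}$. With $C_F:=\max_{|z|\le1}|F(z)|$, we define $J$ as in Theorem~\ref{T:main} using
\begin{equation}\label{E:E0}
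E_0:=\begin{cases}C_F\lambda L_0^p+2L_0^{-1/2}&\text{in case }(-),\\[2pt]
\frac14E_*\min\{1,\lambda L_0^{-1/4}\}&\text{in case }(+).\end{cases}
\end{equation}

\subsection*{STEP 1: Truncation of the field}
We first isolate the part of the field that matters in a cube $\Lambda$ of size $L$. Let $\HH\subset L^2(\PP)$ be the closed linear span of the components $\varphi_\iota(x)$ of the field. Consider the Gaussian vector of the values of $\varphi$ on the grid $\Lambda\cap L^{-a/\theta}\Z^d$. Let $\EE_\Lambda\subset\HH$ be the span of those of its principal components whose standard deviation is at least $L^{-a}$. Put
\begin{equation}
\rho_\Lambda(x):=\varphi(x)-\E[\varphi(x)\mid\EE_\Lambda]\quad\text{and}\quad X_\Lambda(x):=\bigl(\varphi(x),L^a\rho_\Lambda(x)\bigr).
\end{equation}

We call $\Lambda$ \emph{wild} if $\sup_\Lambda|X_\Lambda|>L$. In case $(+)$, a \emph{hole} in $\Lambda$ is a cell $Q\subset\Lambda$ of the grid $R\Z^d$ such that $F(\varphi)<L^{-1/5}$ on more than half of $Q$. In case $(-)$ there are no holes. A cube is \emph{regular} if it is not wild and has no hole.

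A finite family of cubes $\Lambda^1,\dots,\Lambda^n$ of sizes $\ell_1,\dots,\ell_n$ is \emph{sparse} if
\begin{equation}\label{E:sparse}
\sum_{j\ne i}(\ell_i\ell_j)^{c_2}\dist(\Lambda^i,\Lambda^j)^{-\eta}\le1,\qquad i=1,\dots,n.
\end{equation}
Subfamilies of a sparse family are sparse.

\begin{proposition}[Irregular cubes]\label{P:irr}
Given $b>0$, the following holds once $L_0$ is large. For every sparse family, each of the events ``all $\Lambda^i$ are wild'' and ``all $\Lambda^i$ have a hole'' has probability at most $\prod_i\ell_i^{-b}$.
\end{proposition}

\subsection*{STEP 2: Moving many eigenvalues at once}
The additive shift of \cite{BK} is not available here. For instance, any admissible shift of a monochromatic wave solves the Helmholtz equation and so changes sign in every large ball. We use a dilation instead. Multiplying the components in $\EE_\Lambda$ by $1+s$ multiplies $V$ on $\Lambda$ by nearly $(1+s)^p$, and this moves all low eigenvalues in the same direction. It also affects every other cube, but only weakly. This leads to our main estimate.

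\begin{theorem}[Joint eigenvalue estimate]\label{T:joint}
For every sparse family, every $E\in J$ and all $\varepsilon_1,\dots,\varepsilon_n\in(0,L_0^{-1/2}]$,
\begin{equation}
\PP\Bigl(\Lambda^i\text{ is regular and }\dist\bigl(E,\sigma(H_{\Lambda^i})\bigr)\le\varepsilon_i\text{ for all }i\Bigr)\le\prod_{i=1}^n\ell_i^{c_3}\varepsilon_i.
\end{equation}
\end{theorem}

What matters is that \eqref{E:sparse} does not involve the $\varepsilon_i$. The cubes may influence each other's eigenvalues by far more than $\varepsilon_i$, and yet the bound is a product. Coupling the cubes to independent copies with accuracy $\varepsilon$ would require a separation of order $\varepsilon^{-1/\eta}$. For small $\eta$, the number of positions on that scale outweighs the gain $\varepsilon$.

\subsection*{STEP 3: Reduction to one resonant region}
Set
\begin{equation}\label{E:par}
\begin{gathered}
A:=\lceil(2c_2+2)/\eta\rceil+2,\qquad\alpha:=A+1,\qquad q:=4d\alpha^2,\\
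b:=6q+2c_3+4,\qquad K:=\lceil2\alpha(b+2q)/q\rceil,
\end{gathered}
\end{equation}
and $L_{k+1}:=L_k^\alpha$. A cube of size $L_k$ is said to have \emph{level} $k$. A cube of level $0$ is \emph{$E$-critical} if it is not regular. A cube $\Lambda$ of level $k\ge1$ is $E$-critical if at least one of the following holds:
\begin{enumerate}
\item[(C1)] $\Lambda$ is not regular;
\item[(C2)] $\dist(E,\sigma(H_\Lambda))\le L_k^{-b}$;
\item[(C3)] $\Lambda$ contains $K$ cubes of level $k-1$ that are $E$-critical and at mutual distances at least $L_{k-1}^A$.
\end{enumerate}

We cannot estimate (C3) by multiplying probabilities from the previous level. We therefore unfold it all the way down, into a tree whose leaves satisfy (C1) or (C2). The leaves form a sparse family, so Steps 1 and 2 apply to all of them together.

\begin{theorem}[No two critical cubes]\label{T:two}
For each compact interval $I\subset J$ there is $C_I<\infty$ with the following property. For any $k\ge1$ and any two cubes of level $k$ at distance at least $L_k^A$,
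\begin{equation}
\PP\bigl(\text{for some $E\in I$, both cubes are $E$-critical}\bigr)\le C_IL_k^{-2q}.
\end{equation}
\end{theorem}

\subsection*{STEP 4: Eigenfunction decay}
Call $\Lambda=\Lambda_L(x)$ \emph{$(E,\mu)$-damping} if every $u\in L^2(\Lambda)\cap H^2_{\rm loc}(\Lambda)$ that solves $-\Delta u+Vu=Eu$ in $\Lambda$ obeys
\begin{equation}
\|u\|_{\Lambda_1(x)}\le e^{-\mu L}\|u\|_\Lambda.
\end{equation}
The last ingredient involves no probability.

\begin{theorem}[Gap implies decay]\label{T:det}
Let $E\in J$ and $\bar\mu:=\frac12L_0^{-1/3}$. A cube of any level that is not $E$-critical is $(E,\bar\mu)$-damping.
\end{theorem}

A polynomially bounded solution of $Hu=Eu$ makes all large cubes around some point critical. By Theorem~\ref{T:two} the distant cubes are then not critical, and so $u$ decays.

Sections~\ref{S:trunc}--\ref{S:det} carry out the four steps in this order. Section~\ref{S:end} deduces the main results.

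\section{Connections}

Localization in $d\ge2$ was first obtained on the lattice, through the multiscale analysis of Fr\"ohlich and Spencer \cite{FS} and von Dreifus and Klein \cite{DK1} and the fractional moments of Aizenman and Molchanov \cite{AM}. The continuum theory includes the works of Combes and Hislop \cite{CH}, Klopp \cite{Klopp}, Bourgain and Kenig \cite{BoK}, and Germinet, Hislop and Klein \cite{GHK}. Recent advances, such as those of Li, Liu and Zhang \cite{LLZ} for Bernoulli variables and the preprint \cite{OAI} on the square lattice, concern independent site variables. Correlated lattice potentials are treated in \cite{DK2,AM} under conditions on the law of one variable given the others. For an analytic field, the law of the values in one cell given those outside is a point mass.

The closest predecessor is the theorem of Fischer, Leschke and M\"uller \cite{FLM}; see also Ueki \cite{Ueki} and the survey \cite{LMW}. It gives low-energy localization for Gaussian potentials whose covariance is the autocorrelation of a non-negative function that decays as a power several times larger than $d$. Wegner estimates for some sign-changing, short-range covariances are due to Veseli\'c \cite{Ves} and, later, Tautenhahn. For alloy-type models, Kirsch, Stollmann and Stolz \cite{KSS} allow single-site potentials with power tails, again with an exponent well above $d$. Theorem~\ref{T:main} removes the sign condition, allows any positive exponent, and admits nonlinear functions of the field. What we know of the speckle problem in $d\ge2$ comes from experiments and numerics; see, e.g., Delande and Orso \cite{DO}.

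Cannizzaro, Labb\'e and van Zuijlen \cite{CLZ} have studied the top eigenvalues of correlated Gaussian lattice potentials in large boxes, in the spirit of \cite{BK}. Those eigenvalues diverge with the box. We work in a fixed energy interval, where every scale contributes resonances.

Besides \cite{BK}, the following ideas come from earlier work. Dilating the random variables to move negative eigenvalues is Klopp's vector field method \cite{Klopp,HK}. The convexity argument in Lemma~\ref{L:move}, case $(+)$, is that of Boutet de Monvel, Lenz and Stollmann \cite{BLS}. The induction on scales in Section~\ref{S:det} and the final argument of Section~\ref{S:end} follow \cite{FS,DK1}. Trees of separated boxes are used for strongly correlated percolation by Sznitman \cite{Sz} and by Rodriguez and Sznitman \cite{RoS}, where monotonicity and sprinkling handle the leaves. Resonances are not monotone events, and Theorem~\ref{T:joint}, which handles them, is the main new ingredient.

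\section{Truncation of the field}\label{S:trunc}

Here we prove Proposition~\ref{P:irr}.

\subsection{Local components}
Say that an element of $\HH$ is \emph{attached} to a cube $\Lambda$ of size $L$ if it is a finite linear combination of the variables $\varphi_\iota(y)$, $y\in\Lambda$, whose coefficients have absolute sum at most $L^{c_1}$.

\begin{lemma}\label{L:modes}
We have $\dim\EE_\Lambda\le L^{c_1}$. The unit vectors of $\EE_\Lambda$ and the components of $X_\Lambda(x)$, $x\in\Lambda$, are attached to $\Lambda$. These components have variance at most $C$, and $\E\sup_\Lambda|X_\Lambda|\le C\sqrt{\log L}$.
\end{lemma}

\begin{proof}
The grid carries $N\le L^{d(1+a/\theta)+1}$ scalar variables. Let $\sigma_r^2$ and $v_r$ be the eigenvalues and orthonormal eigenvectors of their covariance matrix. An orthonormal basis of $\EE_\Lambda$ is given by the variables
\[
\sigma_r^{-1}\sum_{y,\iota}v_r(y,\iota)\varphi_\iota(y),\qquad\sigma_r\ge L^{-a}.
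\]
So the coefficients of a unit vector of $\EE_\Lambda$ have absolute sum at most $L^a\sqrt N$. For a component of $L^a\rho_\Lambda(x)$ the sum is at most $L^a(1+L^a\sqrt N)\le L^{c_1}$.

The standard deviation of a component of $\rho_\Lambda(x)$ is the distance from $\varphi_\iota(x)$ to $\EE_\Lambda$. At a grid point its square is $\sum_{\sigma_r<L^{-a}}\sigma_r^2v_r(x,\iota)^2\le L^{-2a}$. By \eqref{E:ass} the distance is therefore at most $CL^{-a}$ everywhere in $\Lambda$.

Orthogonal projections reduce variances, so $\E|X_\Lambda(x)-X_\Lambda(y)|^2\le CL^{2a}|x-y|^{2\theta}$. Dudley's entropy bound \cite[Theorem~1.3.3]{AT} now gives the last claim.
\end{proof}

Consider a sparse family. The covariance between a variable attached to $\Lambda^i$ and one attached to $\Lambda^j$ is at most
\[
\kappa_{ij}:=C_0(\ell_i\ell_j)^{c_1}\dist(\Lambda^i,\Lambda^j)^{-\eta}
\]
in absolute value. By \eqref{E:sparse} and the choice of $c_2$,
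\begin{equation}\label{E:row}
\sum_{j\ne i}\kappa_{ij}\,\ell_j^{c_1+1}\le C_0\,\ell_i^{c_1-c_2}\le\tfrac12\ell_i^{-a}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{P:irr}, wild cubes]
Let $Y:=\sum_i\ell_i\sup_{\Lambda^i}|X_{\Lambda^i}|$. This is the supremum of the centered Gaussian variables $\sum_i\pm\ell_iX_{\Lambda^i,\iota_i}(x_i)$ over all signs, components and points $x_i\in\Lambda^i$. By Lemma~\ref{L:modes} and \eqref{E:row}, their variances are at most $C\sum_i\ell_i^2$, while $\E Y\le\frac12\sum_i\ell_i^2$. If all cubes are wild, then $Y>\sum_i\ell_i^2$. By the Borell--TIS inequality \cite[Theorem~2.1.1]{AT}, this has probability at most $\exp\{-c\sum_i\ell_i^2\}$.
\end{proof}

\subsection{Holes}
A hole forces the field to be nearly a zero of $F$ at many points of one small cell. To see that this is unlikely we need:

\begin{lemma}\label{L:generic}
For each $N\ge1$ and Lebesgue-almost every $(y_1,\dots,y_N)$, the covariance matrix of $(\varphi(y_1),\dots,\varphi(y_N))$ is non-singular.
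\end{lemma}

\begin{proof}
Let $U_z$ be the unitary operator on $\HH$ that translates the field by $z$. Let $\VV_y$ be the $m$-dimensional span of the components of $\varphi(y)$. By induction on $N$ it suffices to show that each finite-dimensional $\WW\subset\HH$ meets $\VV_y$ trivially for almost every $y$.

Suppose not. Let $r\ge1$ be the largest integer such that, for some finite-dimensional $\WW$, the closed set
\[
G(\WW):=\{y\colon\dim(\WW\cap\VV_y)\ge r\}
\]
has positive measure. Choose such a $\WW$ of minimal dimension. Since $G(U_z\WW)=G(\WW)+z$, the set $G(\WW)\cap G(U_z\WW)$ has positive measure for all small $z$.

For almost every $y$ in this set, $(\WW+U_z\WW)\cap\VV_y$ has dimension at most $r$, by the maximality of $r$. The subspaces $\WW\cap\VV_y$ and $U_z\WW\cap\VV_y$ then coincide. So $G(\WW\cap U_z\WW)$ has positive measure, and minimality gives $U_z\WW=\WW$. This holds for small $z$ and hence for all $z$. But \eqref{E:ass} implies that $U_z\to0$ weakly as $z\to\infty$, which is impossible on a non-zero invariant subspace of finite dimension.
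\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:irr}, holes]
Fix an integer $N\ge5p(b+d+1)$. For a cell $Q$, let $T_Q$ be the set of $N$-tuples in $Q^N$ whose covariance matrix is at least $\delta$. By Lemma~\ref{L:generic} and stationarity, we can choose $\delta\in(0,1)$ so that $Q^N\setminus T_Q$ has measure at most $2^{-N-1}R^{dN}$ for all $Q$. It follows that
\begin{equation}\label{E:hole}
\1\{\Lambda^i\text{ has a hole}\}\le\sum_{Q\subset\Lambda^i}\frac{2^{N+1}}{R^{dN}}\int_{T_Q}\prod_{l=1}^N\1\bigl\{F(\varphi(y_l))<\ell_i^{-1/5}\bigr\}\,dy.
\end{equation}

We multiply these bounds over $i$ and take expectations. Fix one tuple for each $i$ and consider the joint covariance matrix of the field at all these points. Its diagonal blocks lie between $\delta$ and $Nm$. By \eqref{E:row} the rest has norm at most $NL_0^{-a}\le\delta/2$. So the matrix lies between $\delta/2$ and $2Nm$. The joint density is thus at most $C^n$ times that of independent vectors $Z$ with law $\mathcal N(0,2NmI_m)$, one for each point.

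After a rotation, $F$ contains the monomial $z_1^p$ with a non-zero coefficient. Conditioning on the other coordinates gives $\PP(|F(Z)|<\varepsilon)\le C\varepsilon^{1/p}$. The expectation of the product of \eqref{E:hole} is therefore at most $\prod_iC\ell_i^{d-N/(5p)}\le\prod_i\ell_i^{-b}$.
\end{proof}

\section{Change of measure}\label{S:change}

This section proves Theorem~\ref{T:joint}.

\subsection{Response to a dilation}
There is $C_d<\infty$ such that, for any cell $Q$ and any set $G$ filling at least half of it,
\begin{equation}\label{E:poinc}
\|f\|_Q^2\le C_d\bigl(R^2\|\nabla f\|_Q^2+\|f\|_G^2\bigr),\qquad f\in H^1(Q).
\end{equation}
This follows from the Poincar\'e inequality on $Q$. Take $G:=\{x\in Q\colon F(\varphi(x))\ge L^{-1/5}\}$, use $L^{1/5}\le R^2L^{1/4}$ and sum over cells. In case $(+)$ we get, on any regular cube $\Lambda$ of size $L$,
\begin{equation}\label{E:lower}
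-\Delta+L^{1/4}F(\varphi)\ge E_*\quad\text{as forms on }H_0^1(\Lambda).
\end{equation}

\begin{lemma}\label{L:move}
Let $\Lambda$ be a regular cube of size $L$ and let $e_r(\tau)$ be the $r$-th Dirichlet eigenvalue of $-\Delta+\tau V$ in $\Lambda$. If $e_r(1)\le\sup J+L_0^{-1/2}$, then $r\le L^{d(p+3)}$ and
\begin{equation}
|e_r(\tau)-e_r(1)|\ge(\tau-1)/L,\qquad1\le\tau\le2^p.
\end{equation}
\end{lemma}

\begin{proof}
Since $|V|\le C_FL^{p+1}$ on $\Lambda$, the $r$-th Dirichlet eigenvalue of $-\Delta$ is at most $L^{p+2}$. This gives the bound on $r$.

In case $(-)$ we have $e_r(1)\le-L_0^{-1/2}$. From $-\Delta+\tau V\le\tau(-\Delta+V)$ and the min-max principle we get $e_r(\tau)\le\tau e_r(1)$, which implies the claim.

In case $(+)$ we have $e_r(1)\le E_*/2$. With $\vartheta:=(\tau-1)/(L^{1/2}-1)\in[0,1]$,
\[
-\Delta+\tau V=(1-\vartheta)(-\Delta+V)+\vartheta(-\Delta+L^{1/2}V).
\]
As $\lambda L^{1/2}\ge L^{1/4}$, the last operator is at least $E_*$ by \eqref{E:lower}. Hence $e_r(\tau)-e_r(1)\ge\vartheta(E_*-e_r(1))\ge\vartheta E_*/2\ge(\tau-1)/L$.
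\end{proof}

\subsection{Simultaneous dilation}
Fix a sparse family and let $\EE:=\EE_{\Lambda^1}+\dots+\EE_{\Lambda^n}$. Let $\xi$ be the standard Gaussian vector in this finite-dimensional space for which each $g\in\EE$, viewed as a random variable, equals $\langle g,\xi\rangle$. Write $k_\iota(x)$ for the orthogonal projection of $\varphi_\iota(x)$ onto $\EE$. Then $\|k_\iota(x)\|\le1$ and
\[
\varphi(x)=\langle k(x),\xi\rangle+\varphi^\perp(x),
\]
where $\varphi^\perp$ is independent of $\xi$.

Let $\Pi_i$ be the orthogonal projection of $\EE$ onto $\EE_{\Lambda^i}$. These projections need not commute. For $s\in S:=\prod_i[0,\ell_i^{-c_1}]$ define
\begin{equation}
\Theta_s:=I+\sum_is_i\Pi_i\quad\text{and}\quad\varphi^s:=\langle k,\Theta_s\xi\rangle+\varphi^\perp.
\end{equation}
Thus $\varphi^s=\varphi+\sum_is_i\psi_i$, where $\psi_i:=\langle k,\Pi_i\xi\rangle$. Each $g\in\EE$ is a finite linear combination of field values, and the same combination of the values of $\varphi^s$ equals $\langle g,\Theta_s\xi\rangle$. In this way $\rho_\Lambda$, and regularity, make sense for $\varphi^s$.

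\begin{lemma}\label{L:RN}
For any measurable set $\mathcal B$ of fields,
\begin{equation}
\PP(\varphi\in\mathcal B)\le\Bigl(\prod_ie\,\ell_i^{c_1}\Bigr)\,\E\operatorname{Leb}\{s\in S\colon\varphi^s\in\mathcal B\}.
\end{equation}
\end{lemma}

\begin{proof}
The operator $\Theta_s$ is symmetric and $\Theta_s\ge I$, so $\|\Theta_s^{-1}z\|\le\|z\|$ for all $z$. The density of $\Theta_s\xi$ is thus everywhere at least $1/\det\Theta_s$ times that of $\xi$. By Lemma~\ref{L:modes},
\[
\det\Theta_s\le\exp\tr(\Theta_s-I)=\exp\sum_is_i\dim\EE_{\Lambda^i}\le e^n.
\]
Hence $\PP(\varphi\in\mathcal B)\le e^n\PP(\varphi^s\in\mathcal B)$. Now average over $s\in S$.
\end{proof}

We next check that changing $s$ acts on each cube almost as a multiplication.

\begin{lemma}\label{L:local}
Suppose that all the cubes are regular for both $\varphi^s$ and $\varphi^{s'}$. If $s_i'\ge s_i$ and $\tau_0:=(1+s_i')/(1+s_i)$, then
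\begin{equation}
\sup_{\Lambda^i}\bigl|\lambda F(\varphi^{s'})-\tau_0^p\,\lambda F(\varphi^s)\bigr|\le C\ell_i^{-2}|s-s'|.
\end{equation}
\end{lemma}

\begin{proof}
Put $w_j:=\|\Pi_j\xi\|$. The unit vectors of $\EE_{\Lambda^i}$ are attached to $\Lambda^i$. This gives $\|\Pi_i\Pi_j\|\le\kappa_{ij}$ for $j\ne i$ and, since $|\varphi^s|\le\ell_i$ on $\Lambda^i$, also $\|\Pi_i\Theta_s\xi\|\le\ell_i^{c_1+1}$. From
\begin{equation}\label{E:Pi}
\Pi_i\Theta_s\xi=(1+s_i)\Pi_i\xi+\sum_{j\ne i}s_j\Pi_i\Pi_j\xi
\end{equation}
we get $w_i\le\ell_i^{c_1+1}+\sum_{j\ne i}\kappa_{ij}w_j$ for every $i$. By \eqref{E:row}, the number $w:=\max_jw_j\ell_j^{-c_1-1}$ satisfies $w\le1+w/2$. So $w\le2$, and \eqref{E:row} yields
\begin{equation}\label{E:leak}
\sum_{j\ne i}\kappa_{ij}w_j\le\ell_i^{-a}.
\end{equation}

Let $x\in\Lambda^i$. As $\varphi_\iota(x)$ is attached to $\Lambda^i$, we have $|\psi_j(x)|\le\kappa_{ij}w_j$ for $j\ne i$. Next, $\varphi^s(x)-\langle k(x),\Pi_i\Theta_s\xi\rangle$ is the remainder $\rho_{\Lambda^i}(x)$ of the field $\varphi^s$, which is at most $\ell_i^{1-a}$ by regularity. With \eqref{E:Pi} and \eqref{E:leak} this shows
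\[
\bigl|\varphi^s(x)-(1+s_i)\psi_i(x)\bigr|\le2\ell_i^{1-a}.
\]
Inserting these bounds into the identity
\[
\varphi^{s'}-\tau_0\varphi^s=(s_i'-s_i)\Bigl(\psi_i-\frac{\varphi^s}{1+s_i}\Bigr)+\sum_{j\ne i}(s_j'-s_j)\psi_j,
\]
we obtain $|\varphi^{s'}-\tau_0\varphi^s|\le3\ell_i^{1-a}|s-s'|$ on $\Lambda^i$.

Both $\varphi^{s'}$ and $\tau_0\varphi^s$ are bounded by $2\ell_i$ there. On that range, $\lambda F$ has Lipschitz constant at most $C\lambda\ell_i^{p-1}\le C\ell_i^p$. The claim follows from $F(\tau_0z)=\tau_0^pF(z)$ and $a=p+3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:joint}]
Let $\mathcal B$ be the event in the theorem. Fix a realization of the field. For a vector of indices $\mathbf r=(r_1,\dots,r_n)$, let $f_i(s)$ be the $r_i$-th Dirichlet eigenvalue of $-\Delta+\lambda F(\varphi^s)$ in $\Lambda^i$. Let $S_{\mathbf r}$ be the set of $s\in S$ such that all cubes are regular for $\varphi^s$ and $|f_i(s)-E|\le\varepsilon_i$ for all $i$. By Lemma~\ref{L:move}, the set $\{s\colon\varphi^s\in\mathcal B\}$ is the union of at most $\prod_i\ell_i^{d(p+3)}$ sets $S_{\mathbf r}$.

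Take $s,s'\in S_{\mathbf r}$ and an index $i$, and assume by symmetry that $s_i'\ge s_i$. Apply Lemma~\ref{L:move} to the field $\varphi^s$ with $\tau:=\tau_0^p$, noting that $\tau-1\ge(s_i'-s_i)/2$. Together with Lemma~\ref{L:local} and the min-max principle, this gives
\[
\frac{|s_i-s_i'|}{2\ell_i}\le|f_i(s)-f_i(s')|+C\ell_i^{-2}|s-s'|.
\]
Multiply by $2\ell_i$, use $2C/\ell_i\le\frac12$ and maximize over $i$. The result is
\begin{equation}\label{E:inv}
|s-s'|\le\max_i\,4\ell_i\,|f_i(s)-f_i(s')|.
\end{equation}

So the map $s\mapsto(4\ell_if_i(s))_i$ is injective on $S_{\mathbf r}$, and its inverse is $1$-Lipschitz in the maximum norm. Such an inverse does not increase outer Lebesgue measure, because it maps the part of its domain inside any axis-parallel cube into a cube of the same side. Its domain lies in a box with sides $8\ell_i\varepsilon_i$. Therefore $\operatorname{Leb}(S_{\mathbf r})\le\prod_i8\ell_i\varepsilon_i$, and Lemma~\ref{L:RN} yields
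\[
\PP(\mathcal B)\le\prod_i8e\,\ell_i^{c_1+d(p+3)+1}\varepsilon_i\le\prod_i\ell_i^{c_3}\varepsilon_i.\qedhere
\]
\end{proof}

\section{Critical cubes}\label{S:tree}

We now prove Theorem~\ref{T:two}. To leave room for discretizing the energy, we say \emph{nearly $E$-critical} for the notion obtained by doubling the threshold in (C2) at all levels. We denote the corresponding conditions by (C2$'$) and (C3$'$).

\begin{lemma}\label{L:tree}
For $E\in J$ and $k\ge1$, a given cube of level $k$ satisfies {\rm(C3$'$)} with probability at most $L_k^{-b-2q}$.
\end{lemma}

\begin{proof}
By a \emph{tree} we mean a rooted tree of cubes in which each cube of level $l$ is either a leaf or has $K$ children. The children are subcubes of level $l-1$ at mutual distances at least $L_{l-1}^A$. We say that a leaf \emph{fails} if it is wild, or has a hole, or is regular and satisfies (C2$'$). If (C3$'$) holds, then repeated use of the definition produces a tree, rooted at the given cube, whose root is not a leaf and all of whose leaves fail.

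The leaves of any tree form a sparse family. Indeed, fix a leaf and consider the leaves whose last common ancestor with it has level $l+1$. There are at most $K^{l+1}$ of them. They lie at distance at least $L_l^A$ from the fixed leaf, and all sizes involved are at most $L_l$. The sum in \eqref{E:sparse} is thus at most
\[
\sum_{l\ge0}K^{l+1}L_l^{2c_2-A\eta}\le\sum_{l\ge0}K^{l+1}L_l^{-2}\le1.
\]

Fix a tree with leaves of sizes $\ell_1,\dots,\ell_n$ and assign one of the three kinds of failure to each leaf. By Proposition~\ref{P:irr} and Theorem~\ref{T:joint}, the probability that all leaves of one kind fail as assigned is at most the product of $\ell_i^{c_3+1-b}\le\ell_i^{-6q-3}$ over those leaves. The probability of an intersection of three events is at most the geometric mean of their probabilities. Summing over the $3^n$ assignments, we find
\[
\PP(\text{all leaves fail})\le\prod_i3\ell_i^{-2q-1}\le\prod_i\ell_i^{-2q}.
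\]

Call the right-hand side the weight of the tree. Let $W_k$ be the total weight of the trees with a given root of level $k$. Let $W_k'$ be the total weight of those in which the root is not a leaf. Then
\[
W_0=L_0^{-2q},\qquad W_k=L_k^{-2q}+W_k',\qquad W_k'\le\bigl((2L_k)^dW_{k-1}\bigr)^K.
\]
If $W_{k-1}\le L_{k-1}^{-q}=L_k^{-q/\alpha}$, then \eqref{E:par} gives $W_k'\le L_k^{-Kq/(2\alpha)}\le L_k^{-b-2q}$, and so $W_k\le L_k^{-q}$. By induction, the bound on $W_k'$ holds for all $k\ge1$. A union bound over trees finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:two}]
Choose at most $(|I|+1)L_k^b$ points of $I$ so that each $E\in I$ is within $L_k^{-b}$ of one of them, say $E'$. A cube of level $k$ that is $E$-critical is nearly $E'$-critical.

So if both cubes are $E$-critical, then one of them is not regular, or one of them satisfies (C3$'$) at $E'$, or both are regular and satisfy (C2$'$) at $E'$. The two cubes form a sparse family. Proposition~\ref{P:irr}, Lemma~\ref{L:tree} and Theorem~\ref{T:joint} bound the probability by
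\[
4L_k^{-b}+(|I|+1)L_k^b\bigl(2L_k^{-b-2q}+4L_k^{2c_3-2b}\bigr)\le C_IL_k^{-2q}.\qedhere
\]
\end{proof}

\section{Decay of solutions: deterministic estimates}\label{S:det}

Fix $E\in J$. We prove Theorem~\ref{T:det} by induction on the level.

\begin{lemma}\label{L:init}
A regular cube $\Lambda=\Lambda_{L_0}(x)$ is $(E,L_0^{-1/3})$-damping.
\end{lemma}

\begin{proof}
We first note that $H_\Lambda-E\ge g:=L_0^{-1/2}$. In case $(-)$ this follows from $V\ge-C_F\lambda L_0^p$ and \eqref{E:E0}. In case $(+)$, \eqref{E:lower} gives $H_\Lambda\ge4E_0$, and $E_0\ge g$.

Let $\gamma:=\sqrt g/2$ and consider the Lipschitz function
\[
f(y):=\min\bigl\{1,(L_0-1-|y-x|)_+\bigr\}\exp\bigl\{\gamma(L_0-2-|y-x|)_+\bigr\}.
\]
The Euclidean length of $\nabla f$ is at most $\gamma f$ where $|y-x|<L_0-2$, and at most $1$ elsewhere. If $u$ solves the equation in $\Lambda$, then integration by parts shows that the quadratic form of $H_\Lambda-E$ at $fu$ equals $\|u\nabla f\|_\Lambda^2$. Hence
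\[
g\|fu\|_\Lambda^2\le\gamma^2\|fu\|_\Lambda^2+\|u\|_\Lambda^2.
\]
It follows that $\|u\|_{\Lambda_1(x)}\le\sqrt{2/g}\,e^{-\gamma(L_0-3)}\|u\|_\Lambda\le e^{-L_0^{2/3}}\|u\|_\Lambda$.
\end{proof}

\begin{lemma}\label{L:step}
Let $k\ge1$, $l:=L_{k-1}$ and $\mu\in[\bar\mu,1]$. Suppose that all cubes of level $k-1$ that are not $E$-critical are $(E,\mu)$-damping. Then all cubes of level $k$ that are not $E$-critical are $(E,\mu')$-damping, where $\mu':=\mu-Cl^{-1}\log l$.
\end{lemma}

\begin{proof}
Let $L:=L_k$, let $\Lambda=\Lambda_L(x)$ be a cube that is not $E$-critical, and let $u$ solve the equation in $\Lambda$. Call an integer $r\in[2,L-l-4]$ \emph{free} if no $E$-critical cube of level $k-1$ has its center $y$ in the shell $r-1\le|y-x|\le r+2$.

Take a maximal family of $E$-critical subcubes of level $k-1$ at mutual distances at least $l^A$. It has fewer than $K$ members, because (C3) fails. The center of any $E$-critical subcube is within $2l^A$ of the center of a member. So at most $5Kl^A$ integers in $[2,L-l-4]$ are not free.

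Let $r$ be free. Choose a smooth $\chi$, with uniformly bounded first and second derivatives, that equals $1$ on $\Lambda_r(x)$ and is supported in $\Lambda_{r+1}(x)$. Then $\chi u$ lies in the domain of $H_\Lambda$. Since (C2) fails,
\[
\|u\|_{\Lambda_r(x)}\le L^b\|(H_\Lambda-E)\chi u\|_\Lambda=L^b\|2\nabla\chi\cdot\nabla u+u\Delta\chi\|_\Lambda.
\]
Regularity gives $E-V\le CL^{p+1}$ on $\Lambda$. By Caccioppoli's inequality, the last norm is at most $CL^{(p+1)/2}$ times the $L^2$ norm of $u$ on the shell $r-1<|y-x|<r+2$.

This shell is covered by at most $(2L)^d$ sets $\Lambda_1(y)$ for which $\Lambda_l(y)$ is $(E,\mu)$-damping and contained in $\Lambda_{r+l+2}(x)$. Therefore
\begin{equation}\label{E:radial}
\|u\|_{\Lambda_r(x)}\le L^{b+p+d+1}e^{-\mu l}\,\|u\|_{\Lambda_{r+l+2}(x)}.
\end{equation}
The prefactor is less than one, as $\mu l\ge\frac12l^{2/3}$.

Starting from radius $1$, move out to the next free radius, apply \eqref{E:radial}, and repeat. Since $L=l^{A+1}$, the number of applications is at least
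\[
\frac{L-l-5-5Kl^A}{l+2}\ge\frac Ll\Bigl(1-\frac Cl\Bigr).
\]
Each one gains a factor $\exp\{-\mu l+C\log l\}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:det}]
Start from Lemma~\ref{L:init} and iterate Lemma~\ref{L:step}. The total loss in the rate is at most $C\sum_{k\ge0}L_k^{-1}\log L_k\le\frac12L_0^{-1/3}$, so the rate never drops below $\bar\mu$.
\end{proof}

\section{Spectral and dynamical localization}\label{S:end}

\subsection{Two preliminary facts}
We begin with the location of the spectrum, which shows that the theorems are not vacuous.

\begin{lemma}\label{L:spec}
Almost surely, $\sigma(H)=\R$ in case $(-)$ and $\sigma(H)=[0,\infty)$ in case $(+)$.
\end{lemma}

\begin{proof}
For $v\in\R^m$ and $t\ge0$, the bounded function $\psi(x):=t\,\mathsf C(x)v$ belongs to the Cameron--Martin space of $\varphi$. So on any given ball, $\varphi$ is uniformly as close to $\psi$ as we wish with positive probability. The field is ergodic, because its covariance tends to zero. Almost surely, this approximation thus occurs on some translate of the ball. Weyl's criterion with compactly supported test functions gives $\sigma(-\Delta+\lambda F(\psi))\subset\sigma(H)$ almost surely.

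The choice $t=0$ yields $[0,\infty)\subset\sigma(H)$, which settles case $(+)$. If $F(v)<0$, the bottom of the spectrum of $-\Delta+\lambda F(\psi)$ depends continuously on $t$ and runs from $0$ to $-\infty$. Taking all rational $t$ and using that $\sigma(H)$ is closed settles case $(-)$.
\end{proof}

\begin{lemma}\label{L:trace}
Almost surely there is $M<\infty$ such that, for all $y\in\Z^d$,
\begin{equation}
\tr\bigl(\1_{\Lambda_1(y)}\1_J(H)\1_{\Lambda_1(y)}\bigr)\le M\log^{pd/4}(e+|y|).
\end{equation}
\end{lemma}

\begin{proof}
The operators $H_n:=-\Delta+\max\{V,-n\}$ converge to $H$ on the core $C_c^\infty(\R^d)$, hence in the strong resolvent sense. Pick a continuous $f$ with $\1_J\le f\le\1_{(-\infty,E_0+1]}$. By Fatou's lemma it suffices to prove the bound for $f(H_n)$, uniformly in $n$.

Let $t:=\log^{-p/2}(e+|y|)\le1$, and note that $f(H_n)\le e^{E_0+1}e^{-tH_n}$. The growth bound on $\varphi$ gives $V(y+z)\ge-M'(t^{-1}+|z|)$ for a random $M'<\infty$ that does not depend on $y$ or $z$. By the Feynman--Kac formula and the Gaussian tails of the Brownian bridge, the diagonal of the kernel of $e^{-tH_n}$ is at most $M''t^{-d/2}$ on $\Lambda_1(y)$, where $M''$ depends only on $M'$ and $d$.
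\end{proof}

We also use the expansion in generalized eigenfunctions \cite{PSW} in the following form. Let $\omega(x):=(1+|x|)^{-d}$ and suppose that $\omega\1_I(H)\omega$ has finite trace. Then, for spectrally almost every $E\in I$, there is a distributional solution $u\ne0$ of $Hu=Eu$ with $\omega u\in L^2(\R^d)$. Lemma~\ref{L:trace} verifies the hypothesis for $I\subset J$. Since $V$ is locally bounded, $u\in H^2_{\rm loc}(\R^d)$.

\subsection{Proofs of the main results}
Theorem~\ref{T:two} and the choice $q=4d\alpha^2$ allow us to apply the Borel--Cantelli lemma. In view of Theorem~\ref{T:det}, the following holds almost surely for each compact interval $I\subset J$, each $x\in\Z^d$ and all large $k$:
\begin{equation}\label{E:alt}
\begin{gathered}
\text{if $E\in I$, $y\in\Z^d$ and }2L_k^A\le|y-x|\le L_{k+2},\\
\text{then $\Lambda_{L_k}(x)$ or $\Lambda_{L_k}(y)$ is $(E,\bar\mu)$-damping.}
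\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $E\in I$ and let $u\ne0$ solve $Hu=Eu$ with $\omega u\in L^2(\R^d)$. Then $U(y):=\|u\|_{\Lambda_1(y)}$ grows at most polynomially. Choose $x\in\Z^d$ with $U(x)>0$. For large $k$, the cube $\Lambda_{L_k}(x)$ cannot be $(E,\bar\mu)$-damping. By \eqref{E:alt}, all $y$ with $2L_k^A\le|y-x|\le L_{k+2}$ then satisfy
\begin{equation}\label{E:sub}
U(y)\le e^{-\bar\mu L_k/2}\max_{|y'-y|\le L_k}U(y').
\end{equation}

Given a distant $y$, choose $k$ with $4L_k^A\le|y-x|<4L_{k+1}^A$. We can iterate \eqref{E:sub} $\lfloor|y-x|/(2L_k)\rfloor$ times without leaving its range of validity. The polynomial bound then gives $U(y)\le e^{-\bar\mu|y-x|/5}$ for all distant $y$.

So $u$ is square integrable, and spectrally almost every $E\in I$ is an eigenvalue. As there are only countably many eigenvalues, the spectrum in $I$ is pure point. The decay bound applies to every eigenfunction with eigenvalue in $I$. Exhausting $J$ by compact intervals shows that $H$ is localized in $J$.

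It remains to choose the parameters. Any given $\lambda>0$ meets the restrictions of Section~\ref{S:road} once $L_0$ is large. In case $(-)$, for small $\lambda$ take $L_0:=\lfloor\lambda^{-1/(p+1)}\rfloor$. Then \eqref{E:E0} shows that $E_0\to0$ as $\lambda\downarrow0$. In case $(+)$, fix any admissible $R$ and, for large $\lambda$, take $L_0:=\lceil\lambda\rceil$. Then $E_0=E_*/4=(4C_dR^2)^{-1}$, which is arbitrarily large for small $R$. Lemma~\ref{L:spec} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:speckle}]
The field $\varphi:=\sqrt2(\operatorname{Re}\mathcal A,\operatorname{Im}\mathcal A)$ has $\mathsf C(0)=I$. The entries of $\mathsf C(x)$ are, up to sign, the real and imaginary parts of the Fourier transform of $\nu$. Assumption~\ref{ass} thus holds with $\theta=1$, and we apply Theorem~\ref{T:main} with $F(z)=\pm\frac12(z_1^2+z_2^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:dyn}]
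Let $(u_j)$ be an orthonormal basis of eigenfunctions for the range of $\1_I(H)$. For a distant $y$, choose $k$ with $2L_k^A\le|y-x|<2L_{k+1}^A$. Applying \eqref{E:alt} at each eigenvalue, we bound the norm in the theorem by
\[
\sum_j\|u_j\|_{\Lambda_1(x)}\|u_j\|_{\Lambda_1(y)}\le e^{-\bar\mu L_k}\sum_j\Bigl(\|u_j\|^2_{\Lambda_{L_k}(x)}+\|u_j\|^2_{\Lambda_{L_k}(y)}\Bigr).
\]
By Lemma~\ref{L:trace} the last sum is at most $L_k^{d+1}$ for large $k$. Since $|y-x|\le L_k^{\alpha^2}$, the claim holds with $\zeta:=1/(2\alpha^2)$.
\end{proof}

\begin{remark}
In case $(-)$, stationarity entered only through Lemma~\ref{L:spec}. Localization in $(-\infty,-E_0]$ therefore holds for any centered Gaussian field with bounded variance whose increments and covariances obey the bounds \eqref{E:ass} uniformly in the base point. An example is the alloy potential $\sum_{z\in\Z^d}\omega_zv(x-z)$ with i.i.d.\ centered Gaussian $\omega_z$, where $v$ is uniformly H\"older continuous, of arbitrary sign, and $O(|x|^{-\gamma})$ for some $\gamma>d/2$.
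\end{remark}

\end{document}
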